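\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbf{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\dd}{\,\mathrm{d}}

\title{Online Matching with Stochastic Rewards:\\
The Optimal Ratio for Arbitrary Probabilities and Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In Online Matching with Stochastic Rewards, introduced by Mehta and Panigrahi (2012), a match pays off only with an edge-dependent probability. Against their non-stochastic benchmark, Huang et al.\ (2023) proved that Ranking is $0.572$-competitive when the probabilities are equal. Ratios above $\frac12$ against this benchmark were known only for equal or small probabilities, and the best hardness bound was $0.594$.

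This paper shows that the optimal competitive ratio is exactly
\[
\Gamma=1-\Big(1-\frac1e\Big)\exp\Big(-\frac{e-2}{e-1}\Big)=0.58384\ldots
\]
for arbitrary success probabilities and arbitrary vertex weights. The algorithm comes from a minimax argument. It rounds the posterior mean of the optimal LP solution, using martingale weights that let us analyze each offline vertex separately. We also show that Ranking is not $0.5728$-competitive, so its known analysis is tight to three decimal places.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Imagine a platform that shows each visitor one apartment for rent. The platform can estimate how likely the visitor is to take each apartment, but it learns the actual decision only after it has chosen what to show. If the visitor declines, she leaves and the apartment stays on the market. The platform wants to rent out as many apartments as possible, and it knows nothing about tomorrow's visitors.

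If every offer were accepted, this would be Online Bipartite Matching, for which Karp, Vazirani, and Vazirani~\cite{KVV} found the optimal ratio $1-\frac1e$. Mehta and Panigrahi~\cite{MP} added the success probabilities and named the problem Online Matching with Stochastic Rewards. They compared algorithms with an offline allocation in which each edge earns its success probability and each offline vertex has a unit budget.

The optimal ratio against this benchmark has remained open. For equal probabilities, Huang, Jiang, Shen, Song, Wu, and Zhang~\cite{HJSSWZ} showed that Ranking is $0.572$-competitive. For infinitesimal probabilities, Huang and Zhang~\cite{HZ} showed that Stochastic Balance is $0.572$-competitive, and $0.576$-competitive if the probabilities are also equal. With neither assumption, the best ratio was the $\frac12$ of Greedy~\cite{MWZ}. On the negative side, the bound $0.621$ of~\cite{MP} was lowered to $0.597$~\cite{ZSZJD} and then to $0.594$~\cite{DiMa}.

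The main obstacle is correlation. When an offline vertex succeeds, later arrivals are diverted to other vertices, which then succeed earlier as well. The analyses in~\cite{HJSSWZ,HZ} control this cascade by structural lemmas that need equal or infinitesimal probabilities. Can we control it with no assumption, and accurately enough to find the optimal ratio?

\subsection{Our Results}

We determine the optimal ratio. Let $\Gamma$ be the constant in the abstract, let $\OPT$ be the non-stochastic benchmark, and let $\LP\ge\OPT$ be the value of the Matching LP (see Section~\ref{sec:prelim}).

\begin{theorem}
\label{thm:main}
There is a randomized online algorithm whose expected objective is at least $\Gamma\cdot\LP$ on every instance, with arbitrary success probabilities and arbitrary vertex weights. No online algorithm is better than $\Gamma$-competitive w.r.t.\ $\OPT$, even with unit weights and equal infinitesimal probabilities.
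\end{theorem}

A sharper analysis of Ranking could not have given this result.

\begin{theorem}
\label{thm:ranking}
With equal success probabilities, the competitive ratio of Ranking w.r.t.\ $\OPT$ is less than $0.5728$.
\end{theorem}

\begin{table}[t]
\centering
\caption{Competitive ratios w.r.t.\ $\OPT$, where $\Gamma=0.58384\ldots$}
\medskip
\begin{tabular}{llcl}
\toprule
Success probabilities & Previous & & This paper\\
\midrule
Equal and infinitesimal & $0.576$ \cite{HZ} & $\to$ & $\Gamma$\\
Equal & $0.572$ \cite{HJSSWZ} & $\to$ & $\Gamma$\\
Infinitesimal & $0.572$ \cite{HZ} & $\to$ & $\Gamma$\\
Arbitrary & $0.5$ \cite{MWZ} & $\to$ & $\Gamma$\\
\midrule
Hardness (all four cases) & $0.594$ \cite{DiMa} & $\to$ & $\Gamma$\\
\bottomrule
\end{tabular}
\end{table}

We start from the posterior matching method of Kesselheim, Molinaro, Patton, and Singla~\cite{KMPS}. By the minimax theorem we may assume that the instance is drawn from a known prior, and we take as a fractional matching the posterior mean of the optimal LP solution.

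Our first contribution is \emph{a rounding of this fractional matching that adapts to successes and failures}. Each unsuccessful vertex has its share multiplied by the reciprocal of the product of its past conditional survival probabilities. The multipliers of any two vertices have expected product at most $1$. After a change of measure, this tells each vertex that its competition is no larger on average than in the fractional matching. We use no other information about the other vertices, which is why unequal probabilities and weights cause no difficulty.

Our second contribution is \emph{a potential function that solves the resulting one-vertex problem with no loss}. It has two parts. A geometric mean measures the uncertainty about the remaining LP load, and a family of concave functions charges for fluctuations of the competition.

The LP also bounds every offline policy that must try an edge to learn its outcome. Theorem~\ref{thm:main} therefore improves Udwani's ratio of $0.531$~\cite{Udwani} against such policies for arbitrary weights and probabilities. It does not determine the optimal ratio against these weaker benchmarks. Also, Theorem~\ref{thm:main} is information-theoretic: the rounding is simple, but we do not have an efficient implementation of the minimax step.

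\subsection{Related Works}

Goyal and Udwani~\cite{GU} studied stochastic benchmarks, and obtained $1-\frac1e$ for decomposable probabilities and $0.596$ for infinitesimal ones. Huang et al.~\cite{HJSSWZ} raised the latter to $0.611$ against offline policies that follow the arrival order. Udwani~\cite{Udwani} was the first to beat $\frac12$ for arbitrary probabilities, with ratios $0.591$ (unweighted) and $0.531$ (weighted) against adaptive offline policies.

Kesselheim et al.~\cite{KMPS} showed that posterior matching is $(1-\frac1e)$-competitive for fractional bipartite matching. Conditional expectations of the offline optimum were used earlier for stochastic arrivals by Tang, Wu, and Wu~\cite{TWW}. Our rounding resembles the multi-way semi-OCS of Gao et al.~\cite{Gao}, which samples an available vertex in proportion to its share times a deterministic multiplier. Dividing by a survival product that depends on the execution is an idea used for online edge coloring by Blikstad, Svensson, Vintan, and Wajc~\cite{BSVW}. Our hard instance is a truncation of the upper triangular graph of~\cite{KVV}.

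\subsection{Paper Outline}

Section~\ref{sec:prelim} defines the model and reduces it to a known prior. Section~\ref{sec:alg} gives the algorithm and the change of measure. Section~\ref{sec:analysis} proves the guarantee in Theorem~\ref{thm:main}. Section~\ref{sec:hard} proves the matching hardness and Theorem~\ref{thm:ranking}. Appendix~\ref{app:missing} verifies two elementary inequalities by hand.

\section{Preliminaries}
\label{sec:prelim}

Let $x^+=\max\{x,0\}$, and let $\E[X;L]=\E[X\mathbf 1_L]$ for an event $L$.

\subsection{Model}

A finite set $U$ of offline vertices with weights $w_u\ge0$ is known in advance. Online vertices arrive one at a time, and their number is not known. On arrival, $v$ reveals its success probabilities $p_{uv}\in[0,1]$ for $u\in U$, and the algorithm matches it to at most one offline vertex. A match to $u$ succeeds independently with probability $p_{uv}$, and the algorithm sees the outcome. A vertex $u$ is \emph{successful} once a match to it has succeeded. We write $\ALG$ for the expected total weight of successful vertices. An \emph{instance} is a finite sequence of arrivals, fixed before the algorithm runs.

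\smallskip\noindent
\emph{Benchmarks.~}
The non-stochastic optimum $\OPT$ is the maximum of $\sum_u w_u\min\{1,\sum_{v\in S_u}p_{uv}\}$ over disjoint sets $S_u$ of online vertices. It is at most the value $\LP$ of the Matching LP:
\[
\max_{x\ge0}\ \sum_{u,v}w_up_{uv}x_{uv}
\qquad\text{s.t.}\qquad
\sum_v p_{uv}x_{uv}\le1\quad\forall u,\qquad
\sum_u x_{uv}\le1\quad\forall v.
\]

\subsection{Reduction to a Known Prior}

Fix $U$ and the weights. A \emph{prior} is a finitely supported distribution over instances.

\begin{lemma}
\label{lem:minimax}
Suppose that for every prior, some online algorithm has $\E[\ALG]\ge\Gamma\cdot\E[\LP]$. Then a single online algorithm has $\ALG\ge\Gamma\cdot\LP$ on every instance.
\end{lemma}

\begin{proof}
An algorithm assigns a distribution over $U\cup\{\text{none}\}$ to each possible record of arrivals, past decisions, and outcomes. The algorithms thus form a product of simplices, which is compact by Tychonoff's theorem. On a fixed instance, $\ALG$ is a polynomial in finitely many coordinates, so $\ALG\ge\Gamma\cdot\LP$ defines a closed set. It suffices to show that any finitely many of these sets intersect.

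For a finite family of instances, consider the finite zero-sum game between deterministic algorithms and instances with payoff $\ALG-\Gamma\cdot\LP$. By the hypothesis and the minimax theorem, some mixture of deterministic algorithms has nonnegative payoff on the whole family. The conditional distributions of its decisions given the record form a point of the intersection.
\end{proof}

\section{Posterior Matching with Martingale Weights}
\label{sec:alg}

\subsection{Algorithm}

Fix a prior, and an optimal LP solution $x$ for each instance in its support. Each offline vertex keeps a number $r_u$, initially $1$. Let $N_u=1/r_u$ while $u$ is unsuccessful, and $N_u=0$ afterwards. When $v$ arrives:
\begin{enumerate}
\item Let $a_{uv}=\E[x_{uv}\mid\text{the arrivals up to and including }v]$. Note that $\sum_u a_{uv}\le1$.
\item Match $v$ to $u$ with probability
\[
\pi_{uv}=\frac{a_{uv}N_u}{\sum_{u'}a_{u'v}N_{u'}}\,.
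\]
If the denominator is zero, let all $\pi_{uv}$ be zero.
\item For every $u$, whether or not it was chosen, multiply $r_u$ by $1-p_{uv}\pi_{uv}$.
\end{enumerate}
If $r_u$ becomes $0$, then $u$ has succeeded with certainty. Hence $N_u$ is well defined.

\subsection{Change of Measure}

In this subsection we fix the arrivals, so the $a_{uv}$ are constants. A \emph{history} lists, for each arrival so far, which offline vertex succeeded, if any. It determines all $r_u$ and $N_u$.

\begin{lemma}
\label{lem:pair}
For $u\ne u'$, we have $\E[N_uN_{u'}]\le1$ at all times.
\end{lemma}

\begin{proof}
The product starts at $1$, and it stays at $0$ once either vertex succeeds. Condition on a history before $v$ in which both are unsuccessful, and let $\alpha=p_{uv}\pi_{uv}$ and $\alpha'=p_{u'v}\pi_{u'v}$. If either equals $1$, the product becomes $0$. Otherwise, since the two successes are mutually exclusive, the product is multiplied in expectation by $\frac{1-\alpha-\alpha'}{(1-\alpha)(1-\alpha')}\le1$.
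\end{proof}

Fix $u$. Its \emph{competition} at $v$ is $Z=\sum_{u'\ne u}a_{u'v}N_{u'}$. Define a distribution $Q$ over histories by drawing the outcome of each arrival in turn, conditioned on the past and on $u$'s not succeeding at that arrival. If this is impossible because $p_{uv}\pi_{uv}=1$, we \emph{freeze} the history, and set $r_u=0$ and $Z=0$ at all later arrivals.

\begin{lemma}
\label{lem:tilt}
At all times, $\Pr[u\text{ is successful}]=1-\E_Q[r_u]$. At an arrival $v$ with $a=a_{uv}>0$, we have $\E_Q[Z]\le1-a$, and $r_u$ decreases by $p_{uv}H(r_u)$, where
\[
H(r)=\frac1{1/r+Z/a}\,,\qquad H(0)=0.
\]
\end{lemma}

\begin{proof}
The unfrozen histories are those in which $u$ is unsuccessful. The $Q$-probability of such a history is its true probability times $1/r_u=N_u$. This gives the first claim. By Lemma~\ref{lem:pair} it also gives $\E_Q[Z]=\E[N_uZ]\le\sum_{u'\ne u}a_{u'v}\le1-a$. Finally, $r_u\pi_{uv}=a/(a/r_u+Z)=H(r_u)$.
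\end{proof}

\section{Competitive Analysis}
\label{sec:analysis}

We fix an offline vertex $u$ and write $r=r_u$. Throughout, let
\[
\theta=\frac1{e-1}=0.581976\ldots,\qquad T=1-\theta,\qquad\text{so that}\qquad
\Gamma=1-\Big(1-\frac1e\Big)e^{-T}=0.583845\ldots
\]

\subsection{Basics}

\noindent
\emph{Remaining Load.~}
Let $R\in[0,1]$ be the sum of $p_{uv}x_{uv}$ over the arrivals that have not been processed. We describe its posterior distribution by the tail function $q(y)=\Pr[1-R>y\mid\text{the arrivals seen}]$ for $0\le y<1$. For $0<k\le e-1$, define
\[
\Omega_k(q)=\frac{e^{\Lambda}-1}{k}\,,\qquad\text{where}\quad
\Lambda=\int_0^1\ln\big(1+kq(y)\big)\dd y .
\]

\begin{lemma}
\label{lem:omega}
\begin{enumerate}
\item[(a)] $\Omega_k$ is concave in $q$, $\ 0\le\Omega_k(q)\le\int_0^1q$, and $\Omega_k(1)=1$.
\item[(b)] $-\frac{\theta}{1+k}\,\Omega_k\le\partial_k\Omega_k\le0$.
\item[(c)] Let $q_t$ be the tail function of $X+tx\in[0,1]$, where $(X,x)$ takes finitely many values, $0\le x\le1$, and $\E[x]=a>0$. Then $\Omega_k(q_{t+s})$ is smooth in $(k,s)$ for small $s\ge0$, and its right derivative in $t$ is at most $(1+k\Omega_k)f$, where
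\begin{equation}
\label{eq:f}
f=\Big(\frac{1-a}{a}+\frac{k}{\ln(1+k)}\Big)^{-1}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because the geometric mean is concave and at most the arithmetic mean.

For (b), let $j(y)=\ln(1+kq(y))$ and $J=\ln(1+k)$, so $0\le j\le J\le1$. Differentiating $1+k\Omega_k=e^\Lambda$ gives
\[
k(\Omega_k+k\,\partial_k\Omega_k)=e^\Lambda\int_0^1(1-e^{-j})\dd y .
\]
By Jensen's inequality the right side is at most $e^\Lambda-1=k\Omega_k$, which proves the upper bound. By concavity, $1-e^{-j}\ge j(1-e^{-J})/J$. Also $\Lambda e^\Lambda\ge e^\Lambda-1$. So the right side is at least $k\Omega_k(1-e^{-J})/J$, and
\[
(1+k)\,\partial_k\Omega_k\ge-\Big(\frac1{1-e^{-J}}-\frac1J\Big)\Omega_k .
\]
The bracket has derivative $J^{-2}-(2\sinh\frac J2)^{-2}>0$ and equals $\theta$ at $J=1$.

For (c), arrange the atoms on $[0,1]$ in decreasing order of $X+tx$, breaking ties by decreasing $x$. This order remains valid at $t+s$ for small $s\ge0$, and then
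\[
\Lambda=\int_0^1\big(X(z)+(t+s)x(z)\big)\frac{k}{1+kz}\dd z .
\]
Since $0\le x\le1$ and $\int x=a$, the derivative in $s$ is at most $\int_0^a\frac{k}{1+kz}\dd z=\ln(1+ka)$. It remains to show that $\ln(1+ka)/k\le f$. The function $ka/\ln(1+ka)=\int_0^1(1+ka)^z\dd z$ is concave in $a$, so it is at least its chord $1-a+ak/\ln(1+k)=a/f$.
\end{proof}

\noindent
\emph{Value Functions.~}
For $0\le\tau\le T$, let
\[
D=D(\tau)=1-(1-\Gamma)e^\tau,\qquad g=1-D,\qquad b=\sqrt D .
\]
Thus $D'=-g$, and $D$ decreases from $\Gamma$ to $\frac1e$. Informally, $D(\tau)$ is the additional success probability that we can promise for a full unit of remaining load when $r=1-\tau$ with certainty. Since $r$ is random, we use concave functions that touch this curve from below. For $0<\tau\le T$ and a \emph{level} $\ell\ge\theta$, let
\[
\xi=\min\Big\{1,\frac{b\tau}{(1-\ell)^+}\Big\},\qquad
\Phi_\tau(\ell)=D+\tau(1+D)-b\tau\Big(\xi+\frac1\xi\Big),
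\]
where $\xi=1$ for $\ell\ge1$. The function $\Phi_\tau(\ell)$ is continuously differentiable. Checking the cases $\xi<1$ and $\xi=1$ gives
\begin{gather}
\Phi_\tau'(\ell)=1-\xi^2,\qquad
\partial_\tau\Phi_\tau(\ell)=(2D-g\tau)\Big(1-\frac\xi b\Big),\label{eq:derivs}\\
A(\ell):=\ell\,\Phi_\tau'(\ell)-\Phi_\tau(\ell)=g(1-\tau)-D-2b(1-\tau)(\xi-b)-(\xi-b)^2.\label{eq:A}
\end{gather}
Here $2D-g\tau\ge\frac2e-T>0$.

\begin{lemma}
\label{lem:phi}
For $\ell\ge\theta$, we have $\Phi_\tau(\ell)\le\Gamma$ and $\Phi_\tau(\ell)\le1-\frac1{e\ell}$. Moreover, $\Phi_\tau(1)\ge D(\tau)$ and $\Phi_T(\ell)\ge\frac1e$.
\end{lemma}

\begin{proof}
The last two claims hold because $\Phi_\tau$ is non-decreasing and $\Phi_\tau(1-\tau)=D(\tau)$. If $\ell<1$, then by \eqref{eq:derivs} the maximum over $\tau$ is at $\tau=1-\ell$. Its value is $D(1-\ell)=1-\frac{e^{\theta-\ell}}{e\theta}$. This is at most $\Gamma$, and it is at most $1-\frac1{e\ell}$ because $\ell e^{-\ell}\ge\theta e^{-\theta}$. If $\ell\ge1$, then $\Phi_\tau(\ell)=\Phi_\tau(1)$, and both bounds follow by continuity.
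\end{proof}

\noindent
\emph{Certificates.~}
Consider the finitely many histories with positive $Q$-probability, and a function $\rho$ from them to $[0,1]$. If $\rho\not\equiv0$, its \emph{scale} $\lambda$ is the unique positive solution of
\[
\E_Q\big[\min\{\rho/\theta,\lambda\}\big]=\lambda^2 .
\]
If $\rho\equiv0$, let $\lambda=0$. Equivalently, $\lambda$ is the minimum, over sets $L$ of histories, of the largest root of
\begin{equation}
\label{eq:scale}
\lambda^2=\lambda\,Q(L^c)+\E_Q[\rho;L]/\theta .
\end{equation}
In particular $\lambda$ is continuous in $\rho$. For a minimizing set $L$, we have $\rho\le\lambda\theta$ on $L$ and $\rho\ge\lambda\theta$ outside $L$. When $\lambda>0$, define
\[
\chi=\min\Big\{1,\frac{\rho}{\lambda\theta}\Big\},\qquad
\ell=\max\Big\{\theta,\frac\rho\lambda\Big\},\qquad
\nu=\frac{\chi}{\lambda}\,Q .
\]
Then $\nu$ is a probability distribution and $\rho=\lambda\chi\ell$. In effect, a history with small $\rho$ counts as a fraction $\chi$ of a history at level $\theta$.

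Fix a sufficiently small $\epsilon>0$. The \emph{capacity} of $\rho$ is
\[
C(\rho)=\lambda^2\max_{\epsilon\le\tau\le T}\E_\nu\big[\Phi_\tau(\ell)\big],\qquad C(0)=0 .
\]
It is continuous and nonnegative. A \emph{certificate} for $r$ is a pair $(\rho,d)$ with $r\le\rho\le1$ and $0\le d\le C(\rho)$. It claims that success probability $1-\E_Q[\rho]$ has been delivered, and it promises $d$ more for a full unit of remaining load. Its \emph{value} is
\[
M=1-\E_Q[\rho]+d\,\big(1-\Omega_k(q)\big),\qquad\text{where}\quad
\delta=\frac d{\lambda^2},\quad k=\frac1{\max\{\delta,1/e\}}-1 .
\]
By Lemma~\ref{lem:phi} we have $\delta\le\Gamma$, so $0<k\le e-1$. If $d=0$, the last term of $M$ is zero. The certificates form a compact set on which $M$ is continuous. Our \emph{potential} $\Psi(r,q)$ is the largest value of a certificate.

\subsection{Competitive Ratio}

\begin{theorem}
\label{thm:vertex}
For every prior and every offline vertex $u$, the algorithm of Section~\ref{sec:alg} satisfies
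\[
\Pr[u\text{ is successful at the end}]\ \ge\ \Gamma\cdot\E\Big[\sum_vp_{uv}x_{uv}\Big].
\]
\end{theorem}

Multiplying by $w_u$, summing over $u$, and applying Lemma~\ref{lem:minimax} gives the first half of Theorem~\ref{thm:main}. We derive Theorem~\ref{thm:vertex} from the next lemma.

\begin{lemma}[Monotone Potential]
\label{lem:monotone}
Condition on the arrivals up to and including $v$. Let $r,q$ be the values before $v$ is processed, and let $r^+,q^+$ be the values afterwards. Then $\Psi(r^+,q^+)\ge\Psi(r,q)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:vertex}]
The set of certificates does not depend on $q$. By Lemma~\ref{lem:omega}(a), $\Psi$ is therefore convex in $q$. Revealing the next arrival, or revealing that the instance has ended, leaves $Q$ and $r$ unchanged and replaces $q$ by a random function with mean $q$. This does not decrease $\Psi$ in expectation. Processing the arrival does not decrease it either, by Lemma~\ref{lem:monotone}.

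Initially $r\equiv1$, and $(1,D(\epsilon))$ is a certificate by Lemma~\ref{lem:phi}. Hence
\[
\Psi\ge D(\epsilon)\Big(1-\int_0^1q\Big)=D(\epsilon)\cdot\E\Big[\sum_vp_{uv}x_{uv}\Big].
\]
At the end $q\equiv1$, so $\Psi=1-\E_Q[r]$. By Lemma~\ref{lem:tilt}, this is the probability that $u$ is successful on the realized instance. Now let $\epsilon\to0$; the algorithm does not depend on $\epsilon$.
\end{proof}

\subsection{Monotonicity of the Potential}

We now prove Lemma~\ref{lem:monotone}. Write $a=a_{uv}$ and $p=p_{uv}$. If $a=0$ or $p=0$, neither $r$ nor $q$ changes, so assume that both are positive. We work with the histories before $v$, which determine $r^+$. Extending them by the outcome of $v$ preserves every certificate and its value.

For $0\le t\le p$, let $r_t=r-tH(r)$, and let $q_t$ be the tail function of $1-R+tx_{uv}$, where $R$ includes the load of $v$. These interpolate between $(r,q)$ and $(r^+,q^+)$. Fix $t<p$ and a certificate $(\rho,d)$ for $r_t$. We will construct, for small $s>0$, a certificate $(\rho_s,d_s)$ for $r_{t+s}$ whose value under $q_{t+s}$ is at least $M-o(s)$. If $d=0$, the same certificate works. So assume $d>0$, and hence $\lambda>0$.

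\smallskip\noindent
\emph{Speeds.~}
Let $\tau$ attain the maximum in $C(\rho)$. Write $\Phi=\Phi_\tau$ and
\[
\bar\Phi=\E_\nu[\Phi(\ell)],\qquad \bar\xi=\E_\nu[\xi],\qquad B=\E_\nu[A(\ell)]+A(\theta).
\]
We have $\delta\le\bar\Phi$. If $\tau=T$, then $\xi\ge b$ on every history. So \eqref{eq:derivs} and the optimality of $\tau$ give $\bar\xi\ge b$ in all cases, with equality unless $\tau=\epsilon$. Call the certificate \emph{exceptional} if $B<0$ and $\bar\xi>b$.

Let $f$ be as in \eqref{eq:f}. On histories with $\rho>0$, define the \emph{speed} $\sigma$ by
\[
\sigma^*=\frac{H(\rho)}{\lambda f\chi}\,,\qquad
\sigma=\begin{cases}\min\{\sigma^*,4\}&\text{if the certificate is exceptional;}\\ \sigma^*&\text{otherwise.}\end{cases}
\]
Let $\sigma=0$ where $\rho=0$, and let $S=\E_\nu[\sigma]$.

\begin{lemma}[Average Speed]
\label{lem:speed}
We have $\E_\nu[1/\sigma^*]\le1$. Moreover,
\begin{equation}
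\label{eq:cs}
\E_\nu[\varphi\sigma]\ge\big(\E_\nu[\sqrt\varphi]\big)^2
\end{equation}
for every function $\varphi$ with values in $[\frac14,1]$, and for every $\varphi\ge0$ if the certificate is not exceptional. In particular, $S\ge1$.
\end{lemma}

\begin{proof}
Let $\hat\delta=\max\{\delta,\frac1e\}=\frac1{1+k}$. Lemma~\ref{lem:phi} gives $\E_\nu[1/\ell]\le e(1-\delta)$, and $\ell\ge\theta$ gives $\E_\nu[1/\ell]\le e(1-\frac1e)$. Since $\hat\delta\ln(1/\hat\delta)\le\frac1e$,
\[
\E_\nu[1/\ell]\le e(1-\hat\delta)\le\frac{1-\hat\delta}{\hat\delta\ln(1/\hat\delta)}=\frac k{\ln(1+k)}\,.
\]
By $\rho=\lambda\chi\ell$, $\chi\le1$, and Lemma~\ref{lem:tilt},
\[
\E_\nu[1/\sigma^*]=f\,\E_Q\Big[\frac{\chi^2}\rho+\frac{\chi^2Z}a\,;\ \rho>0\Big]
\le f\Big(\E_\nu[1/\ell]+\frac{1-a}a\Big)\le1 .
\]
Let $\eta=\E_\nu[\sqrt\varphi]$. On each history, $\varphi\sigma\ge2\eta\sqrt\varphi-\eta^2/\sigma^*$. If $\sigma=\sigma^*$, this is the AM--GM inequality. If $\sigma=4$ and $\frac14\le\varphi\le1$, it follows from $4\varphi\ge2\sqrt\varphi$ and $\eta\le1$. Taking expectations proves \eqref{eq:cs}.
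\end{proof}

\noindent
\emph{Certificate Updates.~}
Let
\[
\rho_s=\rho-s\lambda f\chi\sigma,\qquad\text{so that}\qquad \E_Q[\rho_s]=\E_Q[\rho]-s\lambda^2fS .
\]
For small $s$ we have $\rho_s\ge r_{t+s}$. This is clear where $\rho>r_t$. Where $\rho=r_t$, it holds because $\lambda f\chi\sigma\le H(r_t)\le H(r)$.

The largest roots of \eqref{eq:scale} for $\rho_s$ are finitely many analytic functions of $s$ near $0$. Hence one set $L$ is minimizing for all small $s\ge0$. We have $\ell=\theta$ on $L$, and $\chi=1$ outside $L$. Let
\[
m=\nu(L),\qquad \mu=\frac{\E_\nu[\sigma;L]}{\theta(1+m)}\,.
\]
A dot will denote the right derivative at $s=0$. Differentiating \eqref{eq:scale} and using $Q(L^c)=\lambda(1-m)$ gives $\dot\lambda=-\lambda f\mu$. Keeping $\tau$ fixed, we have
\[
C(\rho_s)\ \ge\ \lambda_s^2\,\Phi(\theta)+\lambda_s\,\E_Q\big[\Phi(\rho_s/\lambda_s)-\Phi(\theta);\,L^c\big],
\]
with equality at $s=0$. Outside $L$, the derivative of $\rho_s/\lambda_s$ is $f(\mu\ell-\sigma)$. So the derivative of the right side, divided by $\lambda^2f$, is
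\[
-\E_\nu[\Phi'(\ell)\sigma;L^c]+\mu\big(\E_\nu[A(\ell);L^c]-(1+m)\Phi(\theta)\big).
\]
Adding and subtracting $\E_\nu[\Phi'(\ell)\sigma;L]=\mu(1+m)\theta\Phi'(\theta)$ turns this into $-\E_\nu[\Phi'(\ell)\sigma]+\mu B$. By \eqref{eq:derivs},
\begin{equation}
\label{eq:capacity}
C(\rho_s)\ge C(\rho)+s\lambda^2f\big(\E_\nu[\xi^2\sigma]+\mu B-S\big)-o(s).
\end{equation}

The following two inequalities are proved in Appendix~\ref{app:missing}.

\begin{lemma}
\label{lem:numA}
Let $0<\tau\le T$, $\zeta=\tau/T$, and $\omega=b(1-\zeta)$. Then
\[
2\big(g(1-\tau)-D\big)+2b(1-\tau)\omega-\omega^2\ \ge\ (1-0.55\zeta^2)\,\omega(1-b).
\]
\end{lemma}

\begin{lemma}
\label{lem:numB}
Let $0\le m\le1$ and $z=\frac{1-m}{1+m}$. If $0\le\delta\le m\Phi_\tau(\theta)+(1-m)\Phi_\tau(1)$ for some $0<\tau\le T$, then
\[
\delta\big(1+(e-1)(1-z)(1+0.56\,\delta z)\big)\le1 .
\]
\end{lemma}

We use the first to show that the capacity does not fall too fast, and the second to show that $\delta$ does not rise too fast.

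\begin{lemma}[Capacity]
\label{lem:capacity}
$\E_\nu[\xi^2\sigma]+\mu B\ge\bar\Phi$.
\end{lemma}

\begin{proof}
\emph{Case 1: $B\ge0$.} By \eqref{eq:cs}, the left side is at least $\bar\xi^2$. By Jensen's inequality, $\bar\xi\ge b$, and $g\tau\le2D$,
\[
\bar\Phi\le D+\tau(\bar\xi-b)\Big(\frac1{\bar\xi}-b\Big)
\le D+\frac{g\tau}b(\bar\xi-b)\le D+2b(\bar\xi-b)\le\bar\xi^2 .
\]

\emph{Case 2: $B<0$ and $\bar\xi=b$.} Take $\zeta$ and $\omega$ from Lemma~\ref{lem:numA}. At level $\theta$ we have $\xi=b\zeta=b-\omega$. So $\xi$ lies in $[b-\omega,1]$ and has mean $b$, and its variance under $\nu$ satisfies $\Var\le\omega(1-b)$. By \eqref{eq:A}, $B$ is the left side of Lemma~\ref{lem:numA} minus $\Var$. Hence $-B\le0.55\zeta^2\Var$.

Let $\gamma=-B/(\theta(1+m))$, so that $\E_\nu[\xi^2\sigma]+\mu B=\E_\nu[\varphi\sigma]$ for $\varphi=\xi^2-\gamma\mathbf 1_L$. We have $\Var\le(1-\zeta)b(1-b)\le(1-\zeta)/4$. Since $D$ is concave in $\tau$, we also have $D\ge\Gamma(1-\zeta)$. Therefore
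\[
\frac\gamma{(b\zeta)^2}\le\frac{0.55\,\Var}{\theta D}\le\frac{0.55}{4\theta\Gamma}<0.41 .
\]
So on $L$ we have $\varphi>0$ and $\sqrt\varphi\ge b\zeta-\gamma/(1.76\,b\zeta)$. By \eqref{eq:cs} and $\frac{2m}{1+m}\le1$,
\[
\E_\nu[\varphi\sigma]\ge2b\,\E_\nu[\sqrt\varphi]-D
\ge D-\frac{2m\gamma}{1.76\,\zeta}
\ge D-\frac{0.55}{1.76\,\theta}\,\zeta\Var
\ge D-0.54\,\zeta\Var .
\]
On the other hand, $\bar\xi=b$ and $\xi\le1$ give
\[
\bar\Phi=D-\frac\tau b\,\E_\nu\Big[\frac{(\xi-b)^2}\xi\Big]
\le D-\frac T{\sqrt\Gamma}\,\zeta\Var\le D-0.54\,\zeta\Var .
\]

\emph{Case 3: the certificate is exceptional.} Then $\tau=\epsilon$. Let $\bar y=1-\E_\nu[\xi^2]$. The constants in $O(\epsilon)$ below are absolute. At level $\theta$ we have $\xi=O(\epsilon)$, so $m\le\bar y+O(\epsilon)$. By \eqref{eq:A}, $A(\ell)=1-\xi^2-\Gamma+O(\epsilon)$, so
\[
B=\bar y-(2\Gamma-1)+O(\epsilon).
\]
As $B<0$, we get $\bar y\le0.168+O(\epsilon)$. As $\sigma\le4$, we have $\mu\le4m/\theta$, and
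\[
\mu B\ge-\frac4\theta\,\bar y\,(2\Gamma-1-\bar y)-O(\epsilon)
\ge-\frac{(2\Gamma-1)^2}\theta-O(\epsilon)\ge-0.049-O(\epsilon).
\]
Since $\min\{\sigma,2\}\ge2-1/\sigma^*$, Lemma~\ref{lem:speed} gives
\[
\E_\nu[\xi^2\sigma]\ge\E_\nu[\min\{\sigma,2\}]-2\bar y\ge1-2\bar y\ge0.664-O(\epsilon).
\]
The sum is at least $0.615-O(\epsilon)$, which exceeds $\Gamma\ge\bar\Phi$ for small $\epsilon$.
\end{proof}

We complete the update by setting
\[
d_s=\min\big\{d+s\lambda^2f(\delta-S),\ C(\rho_s)\big\}.
\]
Then $(\rho_s,d_s)$ is a certificate for $r_{t+s}$ for small $s$. By \eqref{eq:capacity}, Lemma~\ref{lem:capacity}, and $\delta\le\bar\Phi$, the minimum differs from its first argument by $o(s)$. Hence
\begin{equation}
\label{eq:dots}
\dot d=\lambda^2f(\delta-S),\qquad \dot\delta=f(\delta-S+2\delta\mu).
\end{equation}

\begin{lemma}[Drift]
\label{lem:drift}
$\theta\dot\delta\le f(S-1)$.
\end{lemma}

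\begin{proof}
By \eqref{eq:dots}, the claim is $2\delta\mu\le1-\delta+e(S-1)$. Let
\[
\kappa=\frac{2\delta}{e\theta(1+m)}\le\frac{1.265\,\delta}{1+m}<0.74 .
\]
The claim then reads $\E_\nu[(1-\kappa\mathbf 1_L)\sigma]\ge1-(1-\delta)/e$. By \eqref{eq:cs}, its left side is at least
\[
\big(1-m+m\sqrt{1-\kappa}\big)^2
=1-m\kappa-\frac{m(1-m)\kappa^2}{(1+\sqrt{1-\kappa})^2}
\ge1-m\kappa\big(1+0.44(1-m)\kappa\big).
\]
With $z=\frac{1-m}{1+m}$, we have $em\kappa=(e-1)\delta(1-z)$ and $0.44(1-m)\kappa\le0.56\,\delta z$. The claim now follows from Lemma~\ref{lem:numB}, which applies because $\delta\le\bar\Phi\le m\Phi(\theta)+(1-m)\Phi(1)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:monotone}]
Write $\Omega=\Omega_k(q_t)$. By \eqref{eq:dots}, Lemma~\ref{lem:omega}(c), and $(1+k)\delta\le1$, the updated certificate satisfies
\begin{align*}
\dot M&\ge\lambda^2f\big(S+(\delta-S)(1-\Omega)-\delta(1+k\Omega)\big)-d\,\dot k\,\partial_k\Omega\\
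&\ge\lambda^2f\,\Omega\,(S-1)-d\,\dot k\,\partial_k\Omega .
\end{align*}
If $\dot k\ge0$, this is nonnegative because $S\ge1$ and $\partial_k\Omega\le0$. If $\dot k<0$, then $1+k=1/\delta$ and $\dot k=-\dot\delta/\delta^2$. In that case Lemmas~\ref{lem:omega}(b) and~\ref{lem:drift} give
\[
\dot M\ge\lambda^2\Omega\big(f(S-1)-\theta\dot\delta\big)\ge0 .
\]

Let $\psi(t)=\Psi(r_t,q_t)$. Applying the update to an optimal certificate shows that $\psi(t+s)\ge\psi(t)-o(s)$ for every $t<p$. For $\eta>0$, consider the set of $t\in[0,p]$ with $\psi(t)\ge\psi(0)-\eta t$. It contains $0$. It is closed, because the feasible triples $(t,\rho,d)$ form a compact set on which $M$ is continuous. By the inequality just shown, its largest element must be $p$. Letting $\eta\to0$ gives $\psi(p)\ge\psi(0)$.
\end{proof}

\section{Hardness}
\label{sec:hard}

All instances in this section have unit weights, and every edge has success probability $1/N$. A \emph{group} is a run of $N$ online vertices with the same neighbors. It yields at most one success in expectation. A group is \emph{private} to $u$ if $u$ is its only neighbor. Such a group makes an unsuccessful $u$ succeed with probability at most $\beta=1-(1-1/N)^N$, which tends to $1-\frac1e$ as $N\to\infty$.

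\subsection{All Algorithms}

\begin{proof}[Proof of the second half of Theorem~\ref{thm:main}]
Start with $n$ active offline vertices, and let $h=\lfloor e^{-T}n\rfloor$. In round $i=1,\dots,n-h$, a group adjacent to all $n-i+1$ active vertices arrives, and then a uniformly random active vertex is deactivated. Finally, each of the $h$ remaining active vertices receives a private group. Giving each round to the vertex deactivated after it, and each private group to its neighbor, shows that $\OPT=n$.

Consider any algorithm, and let $s_i\le1$ be the expected number of vertices that become successful in round $i$. Such a vertex is among the last $h$ with probability $h/(n-i+1)$, whatever has happened so far. Hence
\[
\E[\ALG]\le\sum_is_i+\beta\Big(h-\sum_i\frac{s_ih}{n-i+1}\Big)
\le n-h+\beta h\Big(1-\sum_{j=h+1}^n\frac1j\Big),
\]
where the second step holds because each $s_i$ has a nonnegative coefficient. Divide by $n$ and let $n,N\to\infty$. Since $(1-\frac1e)(1-T)=\frac1e$, the bound tends to $1-e^{-T}+e^{-T}/e=\Gamma$.
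\end{proof}

\subsection{Ranking}

Ranking draws independent uniform ranks in $[0,1]$ for the offline vertices, and gives each arrival to its unsuccessful neighbor of smallest rank.

\begin{proof}[Proof of Theorem~\ref{thm:ranking}]
Take a pool of $n$ offline vertices. First, $h=\lfloor0.62n\rfloor$ groups arrive. Each is adjacent to the whole pool and to one extra offline vertex of its own. Then every pool vertex receives a private group. Thus $\OPT=n+h$.

As the probabilities are equal, we may toss one coin per online vertex, with heads meaning that its match succeeds. Let $J_i$ be the number of successful pool vertices after $i\le h$ groups. They are the pool vertices with the $J_i$ smallest ranks. Fix $N$ and let $n\to\infty$. With probability $1-o(1)$, the first $h$ groups have at most $n-N$ heads, and the $j$-th smallest pool rank is $j/n+o(1)$ uniformly in $j$.

While the pool is not exhausted, each head in group $i+1$ makes a pool vertex successful, except for at most one that goes to the extra vertex. The exception requires that the group has a head, and that the extra vertex has rank below the $(J_i+N)$-th smallest pool rank. The group's coins and the extra rank are independent of each other, of $J_i$, and of the pool ranks. So, uniformly in $i$,
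\[
\E[J_{i+1}]\ge\E[J_i]+1-\beta\,\E[J_i]/n-o(1).
\]
This gives $\beta\,\E[J_h]\ge n(1-e^{-0.62\beta})-o(n)$. Since $\ALG\le h+\beta(n-\E[J_h])$,
\[
\frac{\ALG}{\OPT}\le\frac{0.62+\beta-1+e^{-0.62\beta}}{1.62}+o(1).
\]
As $N\to\infty$, the fraction tends to $0.57276\ldots$
\end{proof}

\begin{thebibliography}{99}

\bibitem{BSVW}
J.~Blikstad, O.~Svensson, R.~Vintan, and D.~Wajc.
Online edge coloring is (nearly) as easy as offline. In \emph{STOC}, 2024.

\bibitem{Gao}
R.~Gao, Z.~He, Z.~Huang, Z.~Nie, B.~Yuan, and Y.~Zhong.
Improved online correlated selection. In \emph{FOCS}, 2021.

\bibitem{GU}
V.~Goyal and R.~Udwani.
Online matching with stochastic rewards: Optimal competitive ratio via path-based formulation.
\emph{Operations Research}, 71(2):563--580, 2023.

\bibitem{HJSSWZ}
Z.~Huang, H.~Jiang, A.~Shen, J.~Song, Z.~Wu, and Q.~Zhang.
Online matching with stochastic rewards: Advanced analyses using configuration linear programs.
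arXiv:2309.10289, 2023.

\bibitem{HZ}
Z.~Huang and Q.~Zhang.
Online primal dual meets online matching with stochastic rewards: Configuration LP to the rescue. In \emph{STOC}, 2020.

\bibitem{KVV}
R.~M. Karp, U.~V. Vazirani, and V.~V. Vazirani.
An optimal algorithm for on-line bipartite matching. In \emph{STOC}, 1990.

\bibitem{KMPS}
T.~Kesselheim, M.~Molinaro, K.~Patton, and S.~Singla.
Online algorithms via minimax and posterior matching. arXiv:2608.01616, 2026.

\bibitem{MP}
A.~Mehta and D.~Panigrahi.
Online matching with stochastic rewards. In \emph{FOCS}, 2012.

\bibitem{MWZ}
A.~Mehta, B.~Waggoner, and M.~Zadimoghaddam.
Online stochastic matching with unequal probabilities. In \emph{SODA}, 2015.

\bibitem{TWW}
Z.~G. Tang, H.~Wu, and J.~Wu.
(Fractional) online stochastic matching via fine-grained offline statistics. In \emph{STOC}, 2022.

\bibitem{Udwani}
R.~Udwani.
Online matching with arbitrary stochastic rewards. arXiv:2611.03598, 2026.

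\bibitem{DiMa}
B.~Zhang et al.
DiMa: Understanding the hardness of online matching problems via diffusion models. In \emph{ICML}, 2025.

\bibitem{ZSZJD}
Q.~Zhang, A.~Shen, B.~Zhang, H.~Jiang, and B.~Du.
Online matching with stochastic rewards: Provable better bound via adversarial reinforcement learning. In \emph{ICML}, 2024.

\end{thebibliography}

\appendix

\section{Missing Proofs from Section~\ref{sec:analysis}}
\label{app:missing}

\subsection{Proof of Lemma~\ref{lem:numA}}

Let $\Delta=T-\tau=T(1-\zeta)$. Since $g=(1-\frac1e)e^{-\Delta}$ and $(1-\frac1e)(1+\theta)=1$,
\[
D-g(1-\tau)=1-e^{-\Delta}\Big(1+\Big(1-\frac1e\Big)\Delta\Big).
\]
In particular, both sides of the lemma vanish at $\zeta=1$. Assume $\zeta<1$. After division by $1-\zeta$, the lemma states that
\begin{equation}
\label{eq:numA}
D\big(1+(1-2T)\zeta\big)-\frac{2(D-g(1-\tau))}{1-\zeta}-(1-0.55\zeta^2)\,b(1-b)\ \ge\ 0 .
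\end{equation}

We use three estimates. First, as a function of $\Delta\ge0$, the quantity $D-g(1-\tau)$ has value $0$ and slope $\frac1e$ at $0$, and its second derivative is at most $1-\frac2e$. Thus
\[
\frac{2(D-g(1-\tau))}{1-\zeta}\le\frac{2T}e+\Big(1-\frac2e\Big)T^2(1-\zeta)\le0.3538-0.046\zeta .
\]
Second, the AM--GM inequality gives $b\le0.35+\frac57D$, so $b(1-b)\le0.35-\frac27D$. Third, $e^{T\zeta}\le1+T\zeta+(e^T-1-T)\zeta^2$ gives
\[
D\ge0.5838-0.174\zeta-0.042\zeta^2 .
\]
Hence the left side of \eqref{eq:numA} is at least
\begin{multline*}
(0.5838-0.174\zeta-0.042\zeta^2)(1.2857+0.1639\zeta-0.1572\zeta^2)-0.7038+0.046\zeta+0.1925\zeta^2\\
\ge\ 0.046-0.083\zeta+0.018\zeta^2+0.020\zeta^3+0.006\zeta^4 ,
\end{multline*}
where we expanded and rounded each coefficient down. The last polynomial is convex on $[0,1]$. At $\zeta=0.8$ its value exceeds $0.0038$ and its slope lies in $(-0.004,0)$. So its tangent there is positive on $[0,1]$, and so is the polynomial. \qed

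\subsection{Proof of Lemma~\ref{lem:numB}}

Let
\[
F(m)=\sup_{0<\tau\le T}\big(m\Phi_\tau(\theta)+(1-m)\Phi_\tau(1)\big).
\]
Then $\delta\le F(m)\le\Gamma$, and $F$ is non-increasing. Write $\zeta=\tau/T$. By \eqref{eq:derivs}, the derivative in $\tau$ of the expression in the supremum has the sign of $b-mb\zeta-(1-m)$.

For $m=\frac15$ this sign is negative, since $b\le\sqrt\Gamma<\frac45$. Letting $\tau\to0$ gives $F(\frac15)=\Gamma-T/5<0.501$.

For $m\ge\frac13$ the sign is positive near $\tau=0$ and nonpositive at $\tau=T$. So the supremum is attained at a zero of the derivative, where $mb(1-\zeta)=(1-m)(1-b)$. Substituting this into the definition of $\Phi_\tau$ gives $F(m)=D-\Delta(1-b)$, with $\Delta=T(1-\zeta)$. Since $g$ is convex in $\tau$,
\[
D-\frac1e=\int_\tau^Tg\le\Delta\Big(1-\frac{b^2}2-\frac1{2e}\Big)\le\Delta\big(1-be^{-1/2}\big).
\]
Using $\Delta b=T(1-b)\frac{1-m}m$ and $b\ge e^{-1/2}$, we obtain
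\begin{equation}
\label{eq:F}
F(m)-\frac1e\le\Delta b\,(1-e^{-1/2})\le T(1-e^{-1/2})^2\,\frac{1-m}m\le\frac{0.13\,z}{1-z}\,.
\end{equation}

The left side of the lemma increases with $\delta$ and decreases with $z$. We consider three ranges of $m$.
\begin{itemize}
\item If $m\le\frac15$, then $z\ge\frac23$ and $\delta\le0.584$. The left side is at most $0.584\cdot1.70<1$.
\item If $\frac15\le m\le\frac13$, then $z\ge\frac12$ and $\delta\le0.501$. The left side is at most $0.501\cdot1.98<1$.
\item If $m\ge\frac13$, then $z\le\frac12$ and $0.56\,\delta\le0.3$. By \eqref{eq:F}, the left side is at most
\[
\Big(\frac1e+\frac{0.13\,z}{1-z}\Big)\big(e-1.2z-0.5z^2\big).
\]
This is at most $1$ provided that $0.13e\,(e-1.2z-0.5z^2)\le(1-z)(1.2+0.5z)$. The difference between the two sides is at least $0.239-0.276z-0.324z^2$, which is positive for $0\le z\le\frac12$. \qed
\end{itemize}

\end{document}
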